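\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\can}{2^{\omega}}
\newcommand{\baire}{\omega^{\omega}}
\newcommand{\fseq}{\omega^{<\omega}}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\rest}{{\restriction}}
\newcommand{\conc}{{}^\frown}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conclusion}[theorem]{Conclusion}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\title[Invariant ideals with the Fubini property]{Invariant ideals with the Fubini property:\\ only measure and category}
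\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\it Abstract.} We prove in ZFC that a translation--invariant $\sigma$--ideal of Borel sets in a Polish group, containing all singletons and satisfying Fubini's theorem, is either the meager ideal or the Haar null ideal of a locally compact group. Neither the ccc nor any definability of the ideal is assumed. In particular, Kunen's problem on invariant ccc ideals has a negative answer once the Fubini property is required.

\setcounter{section}{-1}
\section{Introduction}

We show that the meager ideal and the null ideal are singled out by two of their properties, translation invariance and Fubini's theorem.

Kunen \cite{Ku84} treated Cohen and random reals in parallel, starting from a short list of properties common to the two ideals. He asked \cite[Question 1.2]{Ku84} whether these two and their intersection are the only invariant ccc $\sigma$--ideals on $\can$ with a Borel basis. Ros{\l}anowski and Shelah \cite{RoSh97} constructed many others. Thus invariance and the ccc do not give the combinatorial characterization of measure and category that Kunen had suspected (see the introduction of \cite{RoSh04}). But his list also includes Fubini's theorem \cite[Definition 1.3]{Ku84}, and this leaves the following question.

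\begin{problem}\label{prob}
Are the meager ideal and the null ideal the only translation--invariant ccc $\sigma$--ideals on $\can$ which have a Borel basis and the Fubini property?
\end{problem}

We give a positive answer, without using the ccc and for all Polish groups. Here are the notions involved. We identify a $\sigma$--ideal having a Borel basis with the family of its Borel members.

\begin{definition}\label{basic}
\begin{enumerate}
\item An {\em ideal} on a Polish space $X$ is a family $I$ of Borel subsets of $X$, closed under Borel subsets and countable unions, with $\emptyset\in I$ and $X\notin I$. Borel sets not in $I$ are {\em $I$--positive}, and complements of members of $I$ are {\em $I$--conull}. ``For $I$--almost all $x$'' means ``for all $x$ in some $I$--conull set''.
\item An ideal $I$ on a Polish group $G$ is {\em invariant} if $gA\in I$ whenever $A\in I$, $g\in G$.
\item Let $I,J$ be ideals on $X,Y$. The pair $(I,J)$ has {\em the Fubini property} if for every Borel $B\subseteq X\times Y$ such that $B_x\in J$ for all $x\in X$, we have $B^y\in I$ for $J$--almost all $y$. We call $I$ {\em a Fubini ideal} if $(I,I)$ has the Fubini property.
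\item The pair $(I,J)$ has {\em the weak Fubini property} if for every $B$ as in (3), each $J$--positive set contains a point $y$ with $B^y\in I$. The ideals $I,J$ {\em commute} if both $(I,J)$ and $(J,I)$ have the weak Fubini property.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $I$ be an invariant ideal on a Polish group $G$, containing all singletons. The following are equivalent:
\begin{enumerate}
\item[(a)] $I$ is a Fubini ideal;
\item[(b)] $I$ commutes with itself;
\item[(c)] $I$ is the meager ideal, or $G$ is locally compact and $I$ is the Haar null ideal.
\end{enumerate}
\end{theorem}

So on $\R$ or on $\can$, every other invariant ideal containing the singletons admits a Borel set whose vertical sections are all small, while its horizontal sections over some positive set are all positive. In Section 5 we prove a companion result of de Finetti type, in which translations are replaced by permutations of the coordinates.

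The earlier characterizations in this direction assume the ccc together with some definability. Kechris and Solecki \cite{KeSo95} treated ccc ideals generated by closed sets. Rec{\l}aw and Zakrzewski \cite{ReZa00}, whose terminology we follow in \ref{basic}(3), determined the pairs with the Fubini property within a special class of ccc ideals. The closest result is due to Farah and Zapletal \cite{FaZa04}. They proved that (meager, meager) and (null, null) are essentially the only pairs with the Fubini property among ccc ideals which are analytic on $G_\delta$ and, assuming large cardinals, among ccc ideals in $L(\R)$. Their proof rests on Shelah's analysis of Souslin ccc forcing \cite{Sh94} and on Maharam submeasures. An invariant version of their theorem is discussed by Zakrzewski \cite{Za07}, who also showed that two invariant ccc ideals on $\can$ forming a pair with the Fubini property are equal.

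The theorem of Farah and Zapletal does not assume invariance, so it is not contained in ours. Some hypothesis besides the ccc is needed, since \cite{ReZa00} gives a consistent example (from a large cardinal) of another ccc Fubini ideal. What we show is that invariance can replace both the ccc and definability.

No forcing is used below. On a compact abelian group we ask whether the ideal provides a bounded eventually different real. If it does not, we get category (Section 2). If it does, we build an image of the ideal on which any two finite patterns of the same cardinality behave alike, and we get measure (Section 3). Locally compact groups reduce to this case, and the remaining Polish groups are handled in Section 4. The use of eventually different and infinitely equal reals goes back to the work of Miller and Bartoszy\'nski (see \cite[\S2.4]{BaJu95}). Moving points off a nowhere dense set by an infinite sum of small steps is in the spirit of the Galvin--Mycielski--Solovay theorem on strong measure zero sets.

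\begin{notation}
\begin{enumerate}
\item For $B\subseteq X\times Y$ we put $B_x=\{y:(x,y)\in B\}$ and $B^y=\{x:(x,y)\in B\}$.
\item $\M(X)$, $\N(\mu)$ and $\N(G)$ are the ideals of meager, $\mu$--null and Haar null Borel sets, respectively. The last is used only for locally compact $G$.
\item For a prime $p$, $C_p$ is the group $(\Z/p\Z)^\omega$, and $\Fin$ is its subgroup of eventually zero sequences. $\T=\R/\Z$, and $|\theta|$ is the distance from $\theta\in\T$ to $0$.
\item If $T_n$ are countable sets, $e:X\to\prod_nT_n$ is Borel and $s\in\prod_nT_n$, then
\[\Hit(e,s)=\{x\in X: e(x)(n)=s(n)\text{ for infinitely many }n\}.\]
The index set may be any countably infinite set.
\end{enumerate}
\end{notation}

\section{Commuting ideals}

Commutation will mostly be used as follows. Suppose that $I,J$ commute, $R$ is a Borel relation, and for $I$--almost all $x$ we have $R(x,y)$ for $J$--almost all $y$. Then there is a single $y$ such that $R(x,y)$ holds for $I$--almost all $x$. To see this, apply \ref{basic}(4) to the complement of $R$ with the exceptional $x$ removed.

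\begin{definition}
\begin{enumerate}
\item The {\em image} of an ideal $I$ on $X$ under a Borel map $f:X\to X'$ is the ideal $f_*I=\{A\subseteq X'\text{ Borel}: f^{-1}[A]\in I\}$.
\item For an ideal $I$ on $C_p$ we let $I^{\fin}=\{A\subseteq C_p\text{ Borel}: A+\Fin\in I\}$.
\item An ideal is {\em derived from $I$} if it is obtained from $I$ by finitely many applications of these two operations.
\end{enumerate}
\end{definition}

\begin{proposition}\label{derived}
If $I,J$ commute, then every ideal derived from $I$ commutes with every ideal derived from $J$.
\end{proposition}

\begin{proof}
It is enough to apply one operation to $I$. For $f_*I$ and $B\subseteq X'\times Y$, use the hypothesis for the set $\{(x,y):(f(x),y)\in B\}$, noting that the preimage of an $f_*I$--positive set is $I$--positive.

Now consider $I^{\fin}$, and let $B\subseteq C_p\times Y$ be Borel. Suppose that all $B_x$ are in $J$. Then so are all vertical sections of $\{(x+q,y):(x,y)\in B,\ q\in\Fin\}$. Hence each $J$--positive set contains $y$ with $B^y+\Fin\in I$.

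Suppose next that all $B^y$ are in $I^{\fin}$ and $P$ is $I^{\fin}$--positive. Take $q\in\Fin$ with $P+q\notin I$. All horizontal sections of $\{(x+q,y):(x,y)\in B\}$ are in $I$, so $B_x\in J$ for some $x\in P$.
\end{proof}

The next observation says that our ideals do not have the property called (M) in \cite{BRS98}. It is our only substitute for the ccc.

\begin{proposition}\label{perfect}
Assume that $I$ contains all singletons and commutes with itself. Let $J$ be an ideal on $X$ derived from $I$.
\begin{enumerate}
\item If $E\subseteq\can\times X$ is Borel and its sections $E_r$ are pairwise disjoint, then $E_r\in J$ for some $r$.
\item If $X$ is a Polish group, $J$ is invariant, and a Borel set $A$ has pairwise disjoint translates $gA$ for $g$ in a homeomorphic copy of $\can$, then $A\in J$. In particular, if $X$ is not discrete then $J$ contains all singletons.
\end{enumerate}
\end{proposition}

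\begin{proof}
Let $r$ be a Borel injection of the underlying space of $I$ into $\can$, and put $B=\{(x,y):x\in E_{r(y)}\}$. Each $B_x$ has at most one point, so it is in $I$. As $J$ and $I$ commute, some $B^y=E_{r(y)}$ is in $J$. Clause (2) is a special case of (1).
\end{proof}

The following is the classical argument for the uniqueness of Haar measure; compare \cite{Za07}.

\begin{proposition}\label{unique}
Let $I,J$ be commuting invariant ideals on a Polish group $G$. Then $A\in I$ if and only if $A^{-1}\in J$. If moreover $J$ commutes with itself, then $I=J$.
\end{proposition}

\begin{proof}
For $B=\{(x,y):y^{-1}x\in A\}$ we have $B^y=yA$ and $B_x=xA^{-1}$. If $A\in I$, then all $B^y$ are in $I$, so some $B_x$ is in $J$, so $A^{-1}\in J$. The converse is symmetric. For the last assertion apply this also to the pair $J,J$.
\end{proof}

\begin{remark}\label{images}
If $Y,Z$ are perfect Polish spaces, then $\M(Z)$ is an image of $\M(Y)$, because both spaces have dense $G_\delta$ subsets homeomorphic to $\baire$. If $\mu,\nu$ are Borel probability measures on Polish spaces and $\mu$ is atomless, then $\N(\nu)$ is an image of $\N(\mu)$.
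\end{remark}

\begin{proposition}\label{transfer}
Let $I$ be an invariant ideal on a non-discrete Polish group $G$.
\begin{enumerate}
\item If $\M(G)\subseteq I$, then $I=\M(G)$.
\item If $I$ commutes with $\M(Y)$ for a perfect Polish space $Y$, then $I=\M(G)$.
\item If $G$ is locally compact and $I$ commutes with $\N(\mu)$ for an atomless Borel probability measure $\mu$, then $I=\N(G)$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) Countably many translates of a non-meager Borel set cover a comeager set, and $G\notin I$.

2), 3) Haar measure is equivalent to a probability measure. So by \ref{derived} and \ref{images}, $I$ commutes with $\M(G)$ or $\N(G)$, respectively. These ideals are invariant and commute with themselves, so \ref{unique} applies.
\end{proof}

\section{Getting category}

In this section and in \ref{tocantor}--\ref{measure}, $K$ is an infinite compact abelian Polish group, and $J$ is an invariant ideal on $K$ which contains all singletons and commutes with itself. We fix an invariant metric on $K$ and write $\|x\|$ for the distance from $x$ to $0$.

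\begin{definition}
The ideal $J$ is {\em evasive} if there are positive integers $d_n$ and a Borel map $e:K\to\prod_nd_n$ such that $\Hit(e,s)\in J$ for every $s\in\prod_nd_n$.
\end{definition}

If $J$ is not evasive, then each $e$ has some $s$ with $\Hit(e,s)$ positive. Invariance improves this to all $s$, for a suitable $e$.

\begin{proposition}\label{weakguess}
Assume that $J$ is not evasive. Then for any non-empty finite sets $T_n$ there is a Borel map $e:K\to\prod_nT_n$ such that $\Hit(e,s)\notin J$ for every $s\in\prod_nT_n$.
\end{proposition}

\begin{proof}
Recursively choose $g_{n,i}\in K$ (for $i\in T_n$) and $\varepsilon_n>0$. Writing $W_n$ for the finite set of all sums $\sum_{k<n}g_{k,i_k}$, we demand that
\begin{itemize}
\item the sets $W_n+g_{n,i}$, $i\in T_n$, are at distance greater than $4\varepsilon_n$ from one another;
\item $\|g_{n+1,i}\|\leq\varepsilon_n/2$ and $\varepsilon_{n+1}\leq\varepsilon_n/2$.
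\end{itemize}
This is possible as $K$ has no isolated points. For $s\in\prod_nT_n$ the sum $g_s=\sum_ng_{n,s(n)}$ converges, and it lies within $\varepsilon_n$ of $W_n+g_{n,s(n)}$.

For each $n$ partition $K$ into finitely many non-empty Borel sets of diameter less than $\varepsilon_n$. Apply the failure of evasiveness to the map which sends $x$ to the sequence of pieces containing it. We get points $t_n$ such that the set
\[Q=\{x:\|x-t_n\|<\varepsilon_n\text{ for infinitely many }n\}\]
is $J$--positive. Let $e(z)(n)$ be the unique $i$ with $\dist(z,t_n+W_n+g_{n,i})\leq2\varepsilon_n$ if there is one, and a fixed element of $T_n$ otherwise. Then $Q+g_s\subseteq\Hit(e,s)$ for every $s$.
\end{proof}

\begin{theorem}\label{category}
If $J$ is not evasive, then $J=\M(K)$.
\end{theorem}

\begin{proof}
By \ref{transfer}(1) it suffices to show that closed nowhere dense sets are in $J$. Suppose that $F$ is such a set and $F\notin J$.

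Recursively choose finite sets $M_n\subseteq K$ containing $0$, and numbers $\eta_n>0$. Writing $W_n=M_0+\dots+M_{n-1}$ (with $W_0=\{0\}$) and $F_n=F+W_n$, we demand that
\begin{enumerate}
\item[(i)] for each $x\in K$ there is $m\in M_n$ with $\dist(x+m,F_n)>2\eta_n$;
\item[(ii)] $\|m\|\leq\eta_n/2$ for $m\in M_{n+1}$, and $\eta_{n+1}\leq\eta_n/2$.
\end{enumerate}
Since $F_n$ is closed and nowhere dense, each point can be moved off $F_n$ by an arbitrarily small $m$. Compactness then gives (i). By (ii), $\|\sum_{k>n}m_k\|\leq\eta_n$ whenever $m_k\in M_k$.

Let $A_n=\{z:\dist(z,F_n)>\eta_n\}$, and for infinite $S\subseteq\omega$ put
\[E(S)=\{z\in K:\{n:z\in A_n\}\text{ is an infinite subset of }S\}.\]

\begin{claim}\label{ES}
Each set $E(S)$ is $J$--positive.
\end{claim}

\noindent{\em Proof of the claim:}\quad Let $T_n$ be the set of functions from $W_n$ to $M_n$, and let $e:K\to\prod_{n\in S}T_n$ be given by \ref{weakguess}. For $y\in K$ define $h(y)=\sum_nm_n$, where
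\[m_n=e(y)(n)(m_0+\dots+m_{n-1})\ \text{ for }n\in S,\qquad m_n=0\ \text{ for }n\notin S.\]
The map $h$ is Borel.

Fix $x\in F$. If $n\notin S$, then $x+m_0+\dots+m_n\in F_n$, so $x+h(y)\notin A_n$ for every $y$. For $n\in S$ use (i) to choose $s(n)\in T_n$ such that
\[\dist(x+w+s(n)(w),F_n)>2\eta_n\quad\text{for all }w\in W_n.\]
If $e(y)(n)=s(n)$, then $x+h(y)\in A_n$. Thus $\{y:x+h(y)\in E(S)\}$ includes $\Hit(e,s)$, and so it is $J$--positive. This holds for every $x\in F$.

If $E(S)$ were in $J$, then $\{x:x+h(y)\in E(S)\}\in J$ for every $y$. By commutation the positive set $F$ would contain an $x$ with $\{y:x+h(y)\in E(S)\}\in J$. This contradiction proves the claim.
\medskip

Identify $\omega$ with $2^{<\omega}$, and for $r\in\can$ let $S_r=\{r\rest k:k\in\omega\}$. These sets are almost disjoint, so the sets $E(S_r)$ are pairwise disjoint. They are the sections of a Borel subset of $\can\times K$. Now \ref{ES} contradicts \ref{perfect}(1).
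\end{proof}

\section{Getting measure}

Throughout \ref{tocantor}--\ref{measure} we assume that $J$ is evasive, as witnessed by $\langle d_n:n\in\omega\rangle$ and $e$. This will be used in the following way:
\begin{enumerate}
\item[$(*)$] if for each $n$ at most one $i<d_n$ is declared bad, then for $J$--almost all $y$ the value $e(y)(n)$ is bad for only finitely many $n$.
\end{enumerate}
The first step is to move to a group with many automorphisms.

\begin{proposition}\label{tocantor}
For some prime $p$ there is an invariant ideal $J'$ on $C_p$ derived from $J$.
\end{proposition}

\begin{proof}
Let $\widehat K$ be the countably infinite group of characters $\chi:K\to\T$. If for some prime $p$ it has infinitely many elements of order $p$, then by Pontryagin duality there is a continuous homomorphism of $K$ onto $C_p$. The image of $J$ under it is as required.

So assume that there is no such $p$. Then the map $\chi\mapsto j\chi$ is finite-to-one for each integer $j\neq0$.

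\begin{claim}\label{char}
Let $V$ be an open neighbourhood of $0$ in $K$, let $W\subseteq K$ be finite, and let $\delta>0$. There are $\chi\in\widehat K$ and $g\in V$ such that $|\chi(g)-\frac12|<\delta$ and $|\chi(w)|<\delta$ for all $w\in W$.
\end{claim}

\noindent{\em Proof of the claim:}\quad Let $\mu$ be the normalized restriction of Haar measure to $V$. For $j\neq0$, the $j$-th Fourier coefficient of the measure $\chi_*\mu$ on $\T$ is the Fourier coefficient of $\mu$ at $j\chi$. By the Riemann--Lebesgue lemma it tends to $0$ as $\chi$ leaves finite sets. Hence $\chi_*\mu$ converges weakly to Lebesgue measure. So for all but finitely many $\chi$ there is $g\in V$ with $|\chi(g)-\frac12|<\delta$.

As $\T^W$ is compact, infinitely many characters are pairwise closer than $\delta$ on $W$. Taking differences, we get infinitely many $\chi$ with $|\chi(w)|<\delta$ on $W$. The claim follows.
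\medskip

Put $\delta_n=1/(5d_n)$. Using \ref{char}, recursively choose $\chi_n\in\widehat K$ and $g_n\in K$ such that $\|g_n\|<2^{-n}$, $|\chi_n(g_n)-\frac12|<\delta_n/4$, and for all $k<n$
\[|\chi_k(g_n)|<2^{-n-2}\delta_k,\qquad|\chi_n(g_k)|<\delta_n/(4n).\]
For $s\in\can$ the sum $g_s=\sum_ns(n)g_n$ converges, and
\begin{equation}\label{shift}
|\chi_n(g_s)-s(n)/2|<\delta_n\quad\text{for all }n.
\end{equation}

Given $x\in K$, call $i<d_n$ bad if $\chi_n(x)+i/(2d_n)$ is within $\delta_n$ of $\{0,\frac12\}$. Modulo $\frac12$ these $d_n$ points are equally spaced, with gaps $1/(2d_n)>2\delta_n$. So at most one $i$ is bad. By $(*)$ and commutation there is $y$ such that, for $\theta_n=e(y)(n)/(2d_n)$, the set
\[D=\{x:\dist(\chi_n(x)+\theta_n,\{0,\tfrac12\})>\delta_n\text{ for all but finitely many }n\}\]
is $J$--conull.

Define $\varphi:K\to C_2$ by letting $\varphi(x)(n)=0$ if $\chi_n(x)+\theta_n\in[0,\frac12)$, and $\varphi(x)(n)=1$ otherwise. By \eqref{shift},
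\[\varphi(x+g_s)\in\varphi(x)+s+\Fin\quad\text{for }x\in D,\ s\in C_2.\]
Hence, if $A\subseteq C_2$ is Borel and $A=A+\Fin$, then the sets $\varphi^{-1}[A+s]$ and $\varphi^{-1}[A]-g_s$ agree on $D$. Therefore $J'=(\varphi_*J)^{\fin}$ is invariant.
\end{proof}

Fix $p$ and $J'$ as above. The next proposition is the main point of this section.

\begin{proposition}\label{blocks}
Let $\langle L_n:n\in\omega\rangle$ be a partition of $\omega$ into non-empty finite sets. Put $Y_n=(\Z/p\Z)^{L_n}$, so that $C_p=\prod_nY_n$. Then $J'$ is preserved by every $\sigma\in\prod_n\Sym(Y_n)$.
\end{proposition}

\begin{proof}
A permutation $\pi$ of the coordinates is an automorphism of the group $C_p$, so $\pi_*J'$ is an invariant ideal. By \ref{derived} and \ref{unique}, $\pi_*J'=J'$.

Split $\omega$ into infinite sets indexed by the pairs $(n,a)$ with $n\in\omega$, $a\in Y_n$. In this way a point $z\in C_p$ is identified with a family of {\em columns} $z_{n,a}\in C_p$. For $a\neq a'$, the translates of the set $\{z:z_{n,a}=z_{n,a'}\}$ by elements supported in the column $(n,a)$ are pairwise disjoint. By \ref{perfect}(2) this set is in $J'$. So the set $D$ of all $z$ whose columns $z_{n,a}$, $a\in Y_n$, are distinct for each $n$ is $J'$--conull.

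Define $\psi:C_p\to\prod_nY_n=C_p$ as follows. For $z\in D$ let $\psi(z)(n)$ be the $a\in Y_n$ for which $z_{n,a}$ is lexicographically largest. Outside $D$ let $\psi$ be constant.

For $\sigma=\langle\sigma_n\rangle\in\prod_n\Sym(Y_n)$ there is a permutation $\pi$ of the coordinates such that $(\pi z)_{n,\sigma_n(a)}=z_{n,a}$ for all $z,n,a$. It preserves $D$ and $J'$, and $\psi(\pi z)=\sigma\psi(z)$ for $z\in D$. Hence $\psi_*J'$ is preserved by every such $\sigma$. Translations of $C_p$ are among these maps, so $\psi_*J'$ is invariant. Using \ref{derived} and \ref{unique} again, we get $\psi_*J'=J'$.
\end{proof}

\begin{theorem}\label{measure}
If $J$ is evasive, then $J=\N(K)$.
\end{theorem}

\begin{proof}
Since $J$ commutes with $J'$, by \ref{transfer}(3) it is enough to show that $J'=\N(C_p)$.

\begin{claim}\label{small}
Let $S\subseteq\omega$, let $L_k$ (for $k\in S$) be disjoint non-empty finite sets, and let $Z_k\subseteq(\Z/p\Z)^{L_k}$ satisfy $|Z_k|\leq p^{|L_k|}/d_k$. Then
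\[\{x\in C_p:x\rest L_k\in Z_k\text{ for infinitely many }k\in S\}\in J'.\]
\end{claim}

\noindent{\em Proof of the claim:}\quad For each $k\in S$ choose permutations $\sigma_{k,i}$, $i<d_k$, of $(\Z/p\Z)^{L_k}$ such that the sets $\sigma_{k,i}[Z_k]$ are pairwise disjoint. Given $x\in C_p$, call $i<d_k$ bad if $x\rest L_k\in\sigma_{k,i}[Z_k]$. By $(*)$ and the commutation of $J'$ with $J$, there is $y\in K$ such that
\[\{x:x\rest L_k\in\sigma_{k,e(y)(k)}[Z_k]\text{ for infinitely many }k\in S\}\in J'.\]
Extend the $L_k$ to a partition of $\omega$ and apply \ref{blocks}. The claim is proved.
\medskip

Let $X\in\N(C_p)$. We cover $X$ by two sets as in \ref{small}, following Bartoszy\'nski (see \cite[\S2.5]{BaJu95}). There are $S_n\subseteq(\Z/p\Z)^n$ such that $\sum_n|S_n|p^{-n}<\infty$ and each $x\in X$ satisfies $x\rest n\in S_n$ for infinitely many $n$. Choose $0=n_0<n_1<\dots$ with
\[p^{n_k}\sum_{n\geq n_{k+1}}|S_n|p^{-n}\leq1/d_k.\]
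Put $L_k=[n_k,n_{k+2})$ and
\[Z_k=\{x\rest L_k:x\in C_p,\ x\rest n\in S_n\text{ for some }n\in[n_{k+1},n_{k+2})\}.\]
Then $|Z_k|\leq p^{|L_k|}/d_k$, and each $x\in X$ has $x\rest L_k\in Z_k$ for infinitely many $k$. Applying \ref{small} to the even $k$ and to the odd $k$, we get $X\in J'$.

Thus $\N(C_p)\subseteq J'$. If some $A\in J'$ had positive measure, then $A+\Fin\in J'$ would have full measure by the zero--one law, and so $C_p\in J'$. Hence $J'=\N(C_p)$.
\end{proof}

\begin{conclusion}\label{lc}
Let $I$ be an invariant ideal on a locally compact Polish group $G$, containing all singletons and commuting with itself. Then $I=\M(G)$ or $I=\N(G)$.
\end{conclusion}

\begin{proof}
As $G\notin I$, the group $G$ is uncountable, hence not discrete. We first find a closed subgroup $H$ which is either infinite compact abelian or isomorphic to $\R$.

By Zelmanov's theorem \cite{Ze92}, every infinite compact group has an infinite abelian subgroup. So if $G$ has an infinite compact subgroup, we can take for $H$ the closure of such an abelian subgroup.

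Suppose that all compact subgroups of $G$ are finite. By the Gleason--Yamabe theorem (see \cite{Tao14}), some open subgroup of $G$ has a compact normal subgroup with Lie quotient. The normal subgroup is finite, so $G$ is a Lie group of positive dimension. A non-trivial one-parameter subgroup either has compact closure or is closed and isomorphic to $\R$ \cite[9.1]{HeRo63}. The former is excluded, so we have $H$.

Let $t:G\to G$ be a Borel selector for the cosets $Hx$ \cite[12.17]{Ke95}, and put $r(x)=xt(x)^{-1}\in H$. Then $r(hx)=hr(x)$ for $h\in H$, so $r_*I$ is an invariant ideal on $H$. If $H$ is $\R$, take its further image on $\T$. In both cases we get an invariant ideal $J$, derived from $I$, on an infinite compact abelian Polish group $K$.

By \ref{derived} and \ref{perfect}(2), $J$ commutes with itself and contains all singletons. By \ref{category} and \ref{measure}, it is $\M(K)$ or $\N(K)$. Since $I$ commutes with $J$, we finish by \ref{transfer}.
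\end{proof}

\section{Groups which are not locally compact}

In \ref{escape}--\ref{nonlc}, $G$ is a Polish group which is not locally compact, and $I$ is an invariant ideal on $G$ which contains all singletons and commutes with itself. Fix a complete compatible metric $\rho$ and a dense set $\{q_j:j\in\omega\}$. All neighbourhoods of $1$ are taken open and symmetric.

Say that a neighbourhood $V$ of $1$ is {\em $n$--small for} a finite set $W$ if $\rho(w,wv)<2^{-n}$ for all $w\in W$, $v\in V$. Infinite products will be formed as follows.
\begin{enumerate}
\item[$(\dagger)$] Let $w_0=1$ and $w_{n+1}=w_nm_n$, where $m_n\in V_n$, $V_n$ is $n$--small for $\{w_n\}$, and $V_{n+1}^3\subseteq V_n$. Then $h=\lim_nw_n$ exists, and $h\in w_nV_n^3$ for every $n$.
\end{enumerate}
Indeed, the sequence is Cauchy, $w_k\in w_nV_nV_{n+1}\cdots V_{k-1}\subseteq w_nV_n^2$ for $k>n$, and the closure of $V_n^2$ lies in $V_n^3$.

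\begin{proposition}\label{escape}
For every Borel $\beta:G\times\fseq\to\omega$ there is $f\in\baire$ such that, for $I$--almost all $x$, we have $f(n)>\beta(x,f\rest n)$ for infinitely many $n$.
\end{proposition}

\begin{proof}
Let $C\subseteq G$ be compact. Then $CC^{-1}$ is nowhere dense, and hence so is $\{(g,h):g^{-1}h\in CC^{-1}\}$. By Mycielski's theorem \cite[19.1]{Ke95} there is a Cantor set of elements $g$ for which the translates $gC$ are pairwise disjoint. So $C\in I$ by \ref{perfect}(2).

Define $u:G\to\baire$ by $u(y)(n)=\min\{j:\rho(y,q_j)<2^{-n}\}$. The preimage under $u$ of a compact set is totally bounded, so it is in $I$. For each $x$ the set
\[\{f\in\baire:f(n)\leq\beta(x,f\rest n)\text{ for all but finitely many }n\}\]
is $\sigma$--compact, so $u(y)$ lies outside it for $I$--almost all $y$. By commutation, $f=u(y)$ works for some $y$.
\end{proof}

\begin{proposition}\label{guess}
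There is a Borel map $e:G\to\baire$ such that $\Hit(e,s)$ is $I$--conull for every $s\in\baire$.
\end{proposition}

\begin{proof}
We begin with a standard consequence of the failure of local compactness.

\begin{claim}\label{separated}
For each neighbourhood $V$ of $1$ there are a neighbourhood $U\subseteq V$ and points $m_i\in V$, $i\in\omega$, such that the sets $m_iU^2$ are pairwise disjoint.
\end{claim}

\noindent{\em Proof of the claim:}\quad Let $d$ be a left-invariant compatible metric. The metric $d(x,y)+d(x^{-1},y^{-1})$ is complete \cite[1.2.2]{BeKe96}. If $V=V^{-1}$ were totally bounded for $d$, it would be totally bounded for this metric, and so have compact closure. Thus there is a neighbourhood $U\subseteq V$ such that finitely many left translates of $U^4$ never cover $V$. Choose $m_i\in V\setminus\bigcup_{k<i}m_kU^4$. The claim is proved.
\medskip

By recursion on $\sigma\in\fseq$, starting with $w_\emptyset=1$, choose $w_\sigma,V_\sigma,U_\sigma$ and $m_{\sigma,i}$ such that
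\begin{itemize}
\item $V_\sigma$ is $|\sigma|$--small for $\{w_\sigma\}$;
\item $U_\sigma$ and $\langle m_{\sigma,i}:i\in\omega\rangle$ are as in \ref{separated} for $V_\sigma$;
\item $w_{\sigma\conc i}=w_\sigma m_{\sigma,i}$ and $V_{\sigma\conc i}^3\subseteq U_\sigma$.
\end{itemize}
By $(\dagger)$, for each $b\in\baire$ the limit $h_b=\lim_nw_{b\rest n}$ exists, and $h_b\in w_{b\rest(n+1)}U_{b\rest n}$ for all $n$.

We index the coordinates of $e(z)$ and $s$ by the countable set $\fseq\times\omega$. Let $\langle a_i:i\in\omega\rangle$ enumerate $\fseq$ without repetitions. For fixed $(\sigma,j)$ the open sets $w_{\sigma\conc i}U_\sigma^2q_j$, $i\in\omega$, are pairwise disjoint. Put
\[e(z)(\sigma,j)=a_i(j)\quad\text{if }z\in w_{\sigma\conc i}U_\sigma^2q_j\text{ and }j<|a_i|,\]
and $e(z)(\sigma,j)=0$ if there is no such $i$.

Let $s:\fseq\times\omega\to\omega$ be given. With each finite or infinite sequence $\tau$ of integers associate the sequence $b_\tau$ of the same length, defined recursively by
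\[a_{b_\tau(n)}=\langle s(b_\tau\rest n,j):j\leq\tau(n)\rangle.\]
Note that $b_\tau\rest n=b_{\tau\rest n}$. For finite $\tau$ let $\beta(x,\tau)$ be the least $j$ with $x\in U_{b_\tau}q_j$. Let $f$ be given by \ref{escape}, and put $b=b_f$.

For $I$--almost all $x$ there are infinitely many $n$ such that $x\in U_{b\rest n}q_j$ for some $j\leq f(n)$. For such $n$ and $j$ we have $h_bx\in w_{b\rest(n+1)}U_{b\rest n}^2q_j$, and therefore
\[e(h_bx)(b\rest n,j)=a_{b(n)}(j)=s(b\rest n,j).\]
Thus $\Hit(e,s)$ includes a translate of an $I$--conull set.
\end{proof}

We need the agreement to occur inside a prescribed infinite set. This is a familiar trick; compare \cite[\S2.4]{BaJu95}.

\begin{proposition}\label{everywhere}
For any non-empty finite sets $T_n$ there is a Borel map $g:G\to\prod_nT_n$ with the following property. If $N\subseteq\omega$ is infinite and $\tau\in\prod_{n\in N}T_n$, then for $I$--almost all $y$ there is $n\in N$ with $g(y)(n)=\tau(n)$.
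\end{proposition}

\begin{proof}
Take $e$ from \ref{guess}. Regard $e(y)(k)$ as a member of the countably infinite set $\bigcup\{\prod_{n\in a}T_n:a\subseteq\omega,\ |a|=k+1\}$. Let $n_k$ be the least element of the domain of $e(y)(k)$ different from $n_0,\dots,n_{k-1}$, and put $g(y)(n_k)=e(y)(k)(n_k)$. Give the other coordinates of $g(y)$ fixed values.

Given $N$ and $\tau$, let $s(k)$ be the restriction of $\tau$ to the first $k+1$ elements of $N$. If $e(y)(k)=s(k)$, then $n_k\in N$ and $g(y)(n_k)=\tau(n_k)$.
\end{proof}

\begin{theorem}\label{nonlc}
$I=\M(G)$.
\end{theorem}

\begin{proof}
By \ref{transfer}(1) it suffices to show that each closed nowhere dense set $F$ is in $I$. Let $\langle O_k:k\in\omega\rangle$ be a decreasing basis of neighbourhoods of $1$.

By recursion on $\sigma\in\fseq$, starting with $W_\emptyset=\{1\}$, choose finite sets $W_\sigma,M_{\sigma,k}$ and neighbourhoods $V_\sigma$ such that $V_\sigma$ is $|\sigma|$--small for $W_\sigma$ and
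\[M_{\sigma,k}=\{1\}\cup(V_\sigma\cap\{q_j:j\leq k\}),\quad W_{\sigma\conc k}=W_\sigma M_{\sigma,k},\quad V_{\sigma\conc k}^3\subseteq V_\sigma\cap O_k.\]
For $x,w\in G$ the set $\{m:wmx\notin F\}$ is open and dense. Hence for all sufficiently large $k$
\begin{equation}\label{off}
(\forall w\in W_\sigma)(\exists m\in M_{\sigma,k})(wmO_kx\cap F=\emptyset).
\end{equation}
Let $\beta(x,\sigma)$ be the least $k$ satisfying \eqref{off}. The function $\beta$ is Borel, and \eqref{off} holds for all $k\geq\beta(x,\sigma)$. Take $f$ from \ref{escape}, so that
\[N(x)=\{n:f(n)>\beta(x,f\rest n)\}\]
is infinite for $I$--almost all $x$.

Let $T_n$ be the set of functions from $W_{f\rest n}$ to $M_{f\rest n,f(n)}$, and let $g$ be given by \ref{everywhere}. For $y\in G$ put $w_0=1$, $m_n=g(y)(n)(w_n)$ and $w_{n+1}=w_nm_n$. By $(\dagger)$, the limit $h(y)=\lim_nw_n$ exists and belongs to $w_nm_nO_{f(n)}$ for every $n$. The map $h$ is Borel.

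Fix $x$ with $N(x)$ infinite. For $n\in N(x)$ use \eqref{off} to choose $\tau(n)\in T_n$ such that
\[w\,\tau(n)(w)\,O_{f(n)}\,x\cap F=\emptyset\quad\text{for all }w\in W_{f\rest n}.\]
For $I$--almost all $y$ we have $g(y)(n)=\tau(n)$ for some $n\in N(x)$, and then $h(y)x\notin F$. By commutation there is $y$ such that $h(y)x\notin F$ for $I$--almost all $x$. So $h(y)^{-1}F\in I$, and hence $F\in I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (c)$\Rightarrow$(a) is given by the theorems of Kuratowski--Ulam and Fubini, and (a)$\Rightarrow$(b) is immediate. The implication (b)$\Rightarrow$(c) is \ref{lc} together with \ref{nonlc}.
\end{proof}

\begin{conclusion}
\begin{enumerate}
\item The answer to Problem \ref{prob} is positive. Thus no solution of Kunen's problem \cite[Question 1.2]{Ku84} is a Fubini ideal.
\item If $I,J$ are commuting invariant ideals on a Polish group $G$, containing all singletons, then $I=J=\M(G)$, or $G$ is locally compact and $I=J=\N(G)$.
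\end{enumerate}
\end{conclusion}

\begin{proof}
1) An invariant ccc ideal on $\can$ contains all singletons, since otherwise all of them would be positive. So \ref{main} applies.

2) By \ref{unique}, each of $I,J$ is the image of the other under inversion. By \ref{derived} each commutes with itself. Now use \ref{unique} and \ref{main}.
\end{proof}

\section{Permutations instead of translations}

Kunen's problem involves a second kind of invariance, under maps of the coordinates. We show that it too leads to measure and category, provided that the ideal is its own Fubini square. For $0\leq t\leq1$ let $\mu_t$ be the product measure on $\can$ for which each coordinate equals $1$ with probability $t$.

\begin{definition}
Let $I$ be an ideal on $\can$.
\begin{enumerate}
\item $I$ is {\em permutation--invariant} if $\{x:x\circ\pi\in A\}\in I$ for all $A\in I$ and all permutations $\pi$ of $\omega$.
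\item Splitting $\omega$ into two infinite sets, identify $\can$ with $\can\times\can$. A permutation--invariant ideal $I$ has {\em the product property} if for every Borel $A\subseteq\can\times\can$
\[A\in I\quad\text{if and only if}\quad A_x\in I\text{ for $I$--almost all }x.\]
By permutation invariance, this does not depend on the splitting.
\end{enumerate}
\end{definition}

\begin{theorem}
The permutation--invariant ideals on $\can$ which contain all singletons and have the product property are exactly $\M(\can)$ and the ideals $\N(\mu_t)$, $0<t<1$.
\end{theorem}

\begin{proof}
The listed ideals have these properties. Conversely, let $I$ have them. Exchanging the two factors is a permutation of the coordinates, so $I$ is a Fubini ideal. Also, $A\times\can\in I$ if and only if $A\in I$. Hence for each injection $\pi:\omega\to\omega$ with co-infinite range and each Borel set $A$
\begin{equation}\label{index}
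\{x:x\circ\pi\in A\}\in I\quad\text{if and only if}\quad A\in I.
\end{equation}

Split $z\in\can$ into infinitely many infinite columns $z_0,z_1,\dots$ The diagonal of $\can\times\can$ is in $I$, so by \eqref{index} the columns are distinct for $I$--almost all $z$. Let $\psi(z)(n)=0$ if $z_{2n}$ is lexicographically smaller than $z_{2n+1}$, and $\psi(z)(n)=1$ otherwise. Exchanging $z_{2n}$ and $z_{2n+1}$ for all $n$ with $s(n)=1$ adds $s$ to $\psi(z)$, for $I$--almost all $z$. Thus $\psi_*I$ is an invariant ideal on $C_2$. By \ref{derived}, \ref{perfect}(2) and \ref{main}, it is $\M(C_2)$ or $\N(C_2)$.

\medskip\noindent{\sc Case 1:} $\psi_*I=\M(C_2)$.\quad By \ref{images}, $I$ commutes with the meager ideal of $\Sym(\omega)$. Let $Z$ be the co-countable set of sequences with infinitely many zeros and infinitely many ones. For $x\in Z$ the map $\pi\mapsto x\circ\pi$ from $\Sym(\omega)$ onto $Z$ is continuous and open. So if $A$ is meager, then $x\circ\pi\notin A$ for comeagerly many $\pi$. By commutation $\{x:x\circ\pi\in A\}\in I$ for some $\pi$, whence $A\in I$.

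Thus $\M(\can)\subseteq I$. The images of a non-meager Borel set under the finite permutations cover a comeager set, so $I=\M(\can)$.

\medskip\noindent{\sc Case 2:} $\psi_*I=\N(C_2)$.\quad By \ref{images}, $I$ commutes with $\N(\nu)$ for every Borel probability measure $\nu$ on a Polish space. Partition $\omega$ into sets $L_n,L'_n$ with $|L_n|=|L'_n|=8^n$. Let $a_n(x)$ and $a'_n(x)$ be the frequencies of ones of $x$ on $L_n$ and $L'_n$.

Choose $\pi$ at random, permuting each $L_n\cup L'_n$ uniformly and independently. For fixed $x$, the difference $a_n(x\circ\pi)-a'_n(x\circ\pi)$ has mean $0$ and variance at most $8^{-n}$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely its absolute value is at most $2^{-n}$ for all large $n$. By commutation and permutation invariance, $I$--almost all $x$ satisfy $|a_n(x)-a'_n(x)|\leq2^{-n}$ for all large $n$.

Use the product property to fix a suitable value of $x\rest\bigcup_nL'_n$. We get numbers $c_n\in[0,1]$ such that $I$--almost all $x$ satisfy $|a_n(x)-c_n|\leq2^{-n}$ for all large $n$. Choose $t\in[0,1]$ and $n_0<n_1<\dots$ with $|c_{n_k}-t|\leq2^{-k}$. Then
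\begin{equation}\label{summable}
\sum_k|a_{n_k}(x)-t|<\infty\quad\text{for $I$--almost all }x.
\end{equation}

Now choose $\pi\in\prod_kL_{n_k}$ uniformly at random. For fixed $x$ the coordinates of $x\circ\pi$ are independent, and the $k$-th equals $1$ with probability $a_{n_k}(x)$. If $x$ satisfies \eqref{summable}, then $x\circ\pi$ can be coupled with a $\mu_t$--distributed sequence so that almost surely they differ in finitely many places.

Let $A$ be a $\mu_t$--null Borel set with $A=A+\Fin$. By the coupling, for $I$--almost all $x$ we have $x\circ\pi\notin A$ almost surely. By commutation and \eqref{index}, $A\in I$.

If $t$ were $0$ or $1$, this would put a co-countable set in $I$, which is impossible. So $0<t<1$. Then $A+\Fin$ is $\mu_t$--null whenever $A$ is, and hence $\N(\mu_t)\subseteq I$. By the Hewitt--Savage zero--one law, the images of a $\mu_t$--positive Borel set under the finite permutations cover a set of full measure. Therefore $I=\N(\mu_t)$.
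\end{proof}

\end{document}
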